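\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{frem}[lemma]{Final remark}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rank}}
\begin{document}

\begin{center}
{\LARGE\bf The growth of cotype constants\\[2mm] in spaces of weak cotype}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $E$ be an $n$-dimensional subspace of a Banach space of weak cotype $q$. For $q>2$ Junge bounded the cotype $q$ constant of $E$ by every iterated logarithm of $n$, and he asked whether this remains true for $q=2$. We prove that for $q=2$
\[ C_2(E)\le C\sqrt{\log\log n}, \]
and that this order is attained, even in a space with the Orlicz property. So the answer is negative. For $q>2$ we improve Junge's bound to $C^{\alpha(n)}$, where $\alpha$ is the inverse Ackermann function, and this is optimal up to the value of $C$. In a weak Hilbert space the Euclidean distance of $E$ is $O((\log\log n)^\gamma)$ for some $\gamma<1$, and no fixed $\gamma<1$ serves for all such spaces. Consequently some weak Hilbert space embeds in no weak Hilbert space with an unconditional basis.
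\end{abstract}

\section*{Introduction}

The gap between absolute and unconditional convergence in a Banach space $X$ can be measured by inequalities of the form
\begin{equation}\label{H}
 \sum_{i=1}^k\|x_i\|\le H\,k^{1-1/q}\max_{\pm}\Big\|\sum_{i=1}^k\pm x_i\Big\|
 \qquad(k\in\mathbb N,\ x_i\in X),
\end{equation}
where $2\le q<\infty$. The main theorem of Junge \cite{JU} shows that \eqref{H} is equivalent to weak cotype $q$, and also to an eigenvalue estimate for operators factoring through $\ell_\infty$. Its quantitative part says that such a space is very close to having cotype $q$, provided $q>2$. Namely, for every $l$ the cotype constant $C_q(E)$ of an $n$-dimensional subspace is at most a constant times the $l$-th iterated logarithm of $n$. For $q=2$ this is obtained only for the $(2,1)$-summing norm, and the final remark of \cite{JU} raises the question for $C_2(E)$.

We determine the growth in all cases. Put $A_1(k)=2k$ and $A_{r+1}(k)=A_r^{(k)}(1)$, where the exponent denotes iteration. The inverse Ackermann function is $\alpha(n)=\min\{r\ge1: A_r(3)\ge n\}$.

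\begin{theorem}\label{main}
Let $2\le q<\infty$ and let $X$ be of weak cotype $q$. There is a constant $C$ such that the following holds for all $n\ge16$ and all $n$-dimensional $E\subset X$.
\begin{enumerate}
\item[i)] If $q=2$, then $C_2(E)\le C\sqrt{\log\log n}$.
\item[ii)] If $q>2$, then $C_q(E)\le C^{\alpha(n)}$. If $q=2$, then $\pi_{2,1}(id_E)\le C^{\alpha(n)}$.
\end{enumerate}
These estimates are optimal up to the value of $C$.
\begin{enumerate}
\item[iii)] There are a $K$-convex space with the Orlicz property (hence of weak cotype $2$), a constant $c>0$ and $n$-dimensional subspaces $E_n$ such that $C_2(E_n)\ge c\sqrt{\log\log n}$ for all $n\ge16$.
\item[iv)] For every $q$ there are a space of weak cotype $q$, a constant $c>0$ and $n$-dimensional subspaces $E_n$ such that $C_q(E_n)\ge\pi_{q,1}(id_{E_n})\ge c\,2^{\alpha(n)/(2q)}$ for all $n$.
\end{enumerate}
\end{theorem}

Weak cotype goes back to Milman and Pisier \cite{MIP} and Mascioni \cite{MAS}. For $q=2$ the definition yields $C_2(E)\le C\log n$, and we know of no better general bound in the literature. In the setting of ii), optimizing over $l$ in \cite{JU} gives $C^{\log^*n}$. Part iv) is included for completeness. It is a short deduction from Bellenot's work on Tsirelson's space \cite{BE}, made for $q=2$ in \cite{JN}.

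The comparison of cotype with summing norms began with Maurey and Pisier \cite{MP}. Talagrand proved that a $(q,1)$-summing identity implies cotype $q$ when $q>2$ \cite{TA2}, and that this fails when $q=2$ \cite{TA1}. Parts i) and iii) give the exact size of this failure in dimension $n$. Talagrand \cite[Corollary 1.6]{TA3} also obtained the optimal factor $\sqrt{\log\log N}$ between the cotype 2 constant and the $(2,1)$-summing norm of an operator defined on $\ell_\infty^N$. That result concerns a particular domain and does not give i).

The same methods settle the corresponding problem for weak Hilbert spaces. Let $d_n(X)$ be the supremum of the Banach--Mazur distances $d(E,\ell_2^n)$ over the $n$-dimensional subspaces of $X$. Pisier \cite{PS1,PS2} proved $d_n(X)\le C\log n$ for weak Hilbert spaces. In the presence of an unconditional basis, $d_n(X)$ grows more slowly than every iterated logarithm, by the work of Nielsen and Tomczak-Jaegermann \cite{NT}.

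\begin{theorem}\label{wh}
\begin{enumerate}
\item[i)] For every weak Hilbert space $X$ there are $\gamma<1$ and $C$ such that $d_n(X)\le C(\log\log n)^\gamma$ for all $n\ge16$.
\item[ii)] For every $0<\gamma<1$ there are a weak Hilbert space $Y$ and $c>0$ such that $d_n(Y)\ge c(\log\log n)^\gamma$ for all $n\ge16$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor}
There is a weak Hilbert space which is not isomorphic to a subspace of any weak Hilbert space with an unconditional basis, and which is not $\log$-Hilbertian.
\end{cor}

These two questions are recorded in \cite{ACK} and \cite[Section 4]{JN}, respectively.

Section 1 contains the upper estimates of Theorem \ref{main}. For i) we iterate a blocking argument, in the spirit of \cite{TA2,JU}, but on independent copies of one random vector. A bounded number of steps then treats all approximation numbers with index between $N$ and $N^2$. Part ii) starts from the self-concavity observed in \cite[Section 2]{JU}. Section 2 constructs the examples. The nonlinear maps used there are truncations of the Kalton--Peck map \cite{KP}, the doubling estimate for type and cotype follows \cite{ELP}, and the use of increasingly Hilbertian tails goes back to Johnson \cite{JO}. The new feature is that many scales are coupled through almost orthogonal systems with a common index set. Section 3 treats weak Hilbert spaces.

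\section*{Preliminaries}

We work with real spaces. Theorem \ref{main} follows for complex spaces by restricting scalars in i), ii) and by complexifying the examples. The letters $C,c$ denote positive constants, which may depend on the space under discussion but not on dimensions or vectors. Euclidean norms are written $|\cdot|$. By $(\eps_i)$ and $(g_i)$ we denote independent random signs and standard Gaussian variables. For a finite family in $X$ put
\[ R(x_i)=\Big(\E\Big\|\sum\eps_ix_i\Big\|^2\Big)^{1/2},\qquad
 W(x_i)=\max_\pm\Big\|\sum\pm x_i\Big\|=\sup_{f\in B_{X^*}}\sum|f(x_i)| .\]
Then $C_q(X)$, $\pi_{q,1}(id_X)$ and $T_2(X)$ are the best constants in
\[ \Big(\sum\|x_i\|^q\Big)^{1/q}\le C\,R(x_i),\quad
 \Big(\sum\|x_i\|^q\Big)^{1/q}\le C\,W(x_i),\quad
 R(x_i)\le C\Big(\sum\|x_i\|^2\Big)^{1/2}.\]
We write $C_q^k$ and $T_2^k$ if only $k$ vectors are allowed. The Orlicz property means $\pi_{2,1}(id_X)<\infty$. In a space of dimension $n$, an Auerbach basis gives
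\begin{equation}\label{auer} \sum\|x_i\|\le n\,W(x_i). \end{equation}

For $u:\ell_2^N\to X$ let $\ell(u)=(\E\|\sum g_iue_i\|^2)^{1/2}\ge\|u\|$. The approximation number $a_k(u)$ is the minimum of $\|u|_F\|$ over the subspaces $F$ of codimension less than $k$. The space $X$ is of weak cotype $q$ if $\sup_kk^{1/q}a_k(u)\le C\ell(u)$ for all such $u$. By \cite[Theorem 1.1]{JU}, applied to the complexification, this is equivalent to \eqref{H}.

Rademacher averages are always at most $\sqrt{\pi/2}$ times the Gaussian ones. Under \eqref{H} the space does not contain the $\ell_\infty^n$ uniformly, so the two averages are equivalent \cite{MP}. We use the following standard facts, for which see \cite{TOJ,PS2}. If $\rk u\le d$, then
\begin{equation}\label{pi2}
 \pi_2(u)\le\sqrt d\,\|u\|,\qquad \pi_2(u)\le C\sum_{k\le d}\frac{a_k(u)}{\sqrt k},\qquad \pi_2(u)\le2\pi_2^d(u),
\end{equation}
where $\pi_2^d$ is the 2-summing norm computed with $d$ vectors. If $\dim E=n$ and $K(X)$ is the $K$-convexity constant, then
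\begin{equation}\label{kw}
 d(E,\ell_2^n)\le C\,T_2^n(E)\,C_2(E),\qquad C_2^k(X^*)\le T_2^k(X)\le K(X)\,C_2^k(X^*).
\end{equation}
A space is $K$-convex if and only if it does not contain the $\ell_1^n$ uniformly. It is a weak Hilbert space if and only if it is $K$-convex and both it and its dual are of weak cotype 2. Weak Hilbert spaces are superreflexive, and their duals are weak Hilbert spaces \cite[Chapters 11, 12, 14]{PS2}.

\section{Proof of the main estimates}

Until the end of the proof of part i), $X$ satisfies \eqref{H} with $q=2$. Random vectors are square integrable and take values in a finite dimensional subspace. Put $\sigma(Z)=\sup_{f\in B_{X^*}}(\E f(Z)^2)^{1/2}$. The first lemma is the symmetrization argument of Gin\'e and Zinn.

\begin{lemma}\label{sym}
If $Z_1,\dots,Z_k$ are independent and symmetric, then
\[ \sum_i\E\|Z_i\|\le H\sqrt k\,\Big(4\,\E\Big\|\sum_iZ_i\Big\|+\sum_i\sigma(Z_i)\Big).\]
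\end{lemma}

\begin{proof}
Centering and symmetrization give
\[ \E\sup_f\sum|f(Z_i)|\le\sum\sigma(Z_i)+2\,\E\sup_f\Big|\sum\eps_i|f(Z_i)|\Big| .\]
By the contraction principle \cite[Theorem 4.12]{LT}, the last expectation is at most $2\E\|\sum\eps_iZ_i\|=2\E\|\sum Z_i\|$. Now apply \eqref{H} pointwise.
\end{proof}

\begin{lemma}\label{poly}
If $k\in\mathbb N$ and $u:\ell_2^N\to X$ has rank at most $k^4$, then
\[ \pi_2(u)\le C\big(\ell(u)+\sqrt k\,\|u\|\big).\]
\end{lemma}

\begin{proof}
Let $d=k^4$ and $u\neq0$. By \eqref{pi2} there is a contraction $v:\ell_2^d\to\ell_2^N$ such that the vectors $x_i=uve_i$ satisfy $A:=(\sum\|x_i\|^2)^{1/2}\ge\pi_2(u)/2$. Discard those which vanish and put $p_i=\|x_i\|^2/A^2$. Let $Z$ be $x_i/\sqrt{p_i}$ with probability $p_i$, multiplied by an independent random sign. Then $\|Z\|=A$ and $\sigma(Z)\le\|u\|$.

Let $S_n$ be $n^{-1/2}$ times a sum of $n$ independent copies of $Z$. Since $\sigma(S_n)=\sigma(Z)$, Lemma \ref{sym} for $k$ copies of $S_n$ gives
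\[ \E\|S_n\|\le4H\,\E\|S_{kn}\|+H\sqrt k\,\|u\| .\]
Twelve applications, starting with $S_1=Z$, yield
\[ A\le(4H)^{12}\big(\E\|S_n\|+\sqrt k\,\|u\|\big)\qquad\text{for } n=k^{12}=d^3.\]
Let $n_i$ count the occurrences of the index $i$ among the $n$ samples. Condition on the indices and replace the signs by Gaussian variables. This gives
\[ \E\|S_n\|\le\sqrt{\pi/2}\;\E\Big\|\sum_i\Big(\frac{n_i}{np_i}\Big)^{1/2}g_ix_i\Big\| .\]
Since $n_i$ is binomial,
\[ \|x_i\|\,\E\Big|\Big(\frac{n_i}{np_i}\Big)^{1/2}-1\Big|\le A\sqrt{p_i}\;\E\Big|\frac{n_i}{np_i}-1\Big|\le\frac A{\sqrt n}.\]
Finally $A\le\sqrt d\|u\|$ gives $dA/\sqrt n\le\|u\|$, so that $\E\|S_n\|\le\sqrt{\pi/2}\,(\ell(u)+\|u\|)$.
\end{proof}

\begin{prop}\label{dec}
Put $N_j=2^{2^j}$. Let $m\ge1$ and let $u:\ell_2^N\to X$ satisfy $\ell(u)\le1$ and $\rk u<N_m$. Then $u=\sum_{j=0}^{m-1}u_j$, where
\[ \rk u_j\le N_{j+1},\qquad\|u_j\|\le CN_j^{-1/2},\qquad\sum_{j\in B}\pi_2(u_j)\le C\sqrt{|B|} \]
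for every $B\subset\{0,\dots,m-1\}$.
\end{prop}

\begin{proof}
For $1\le j\le m$ choose $F_j$ of codimension less than $N_j$ with $\|u|_{F_j}\|=a_{N_j}(u)\le CN_j^{-1/2}$. Note that $u$ vanishes on $F_m$. Put $G_0=\ell_2^N$ and $G_j=F_1\cap\dots\cap F_j$. Let $Q_j$ be the orthogonal projection onto $G_j\ominus G_{j+1}$, and let $u_j=uQ_j$. These operators sum to $u$ and have the first two properties.

For a standard Gaussian vector $g$ in $\ell_2^N$, the vectors $u_jg$ are independent and $\sigma(u_jg)=\|u_j\|$. The equivalence of Gaussian moments and Lemma \ref{sym} give
\[ \sum_{j\in B}\ell(u_j)\le C\sqrt{|B|}\,\Big(\ell(u)+\sum_j\|u_j\|\Big)\le C\sqrt{|B|}.\]
Lemma \ref{poly} with $k=\lceil N_j^{1/2}\rceil$ gives $\pi_2(u_j)\le C(\ell(u_j)+N_j^{-1/4})$, and the last terms are summable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} i)]
Given $x_1,\dots,x_N\in E$, define $ue_i=x_i$ and take the least $m$ with $N_m>n$. Then $m\le C\log\log n$, and
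\[ \Big(\sum\|x_i\|^2\Big)^{1/2}\le\pi_2(u)\le C\sqrt m\,\ell(u)\le C\sqrt m\,R(x_i).\qedhere\]
\end{proof}

Part ii) rests on a combinatorial lemma.

\begin{lemma}\label{ack}
Let $0<\theta\le1$. Let $\phi\ge0$ be a nondecreasing function on the subsets of $\{1,\dots,n\}$ such that
\[ \phi(B_1\cup\dots\cup B_k)\ge\theta k\min_l\phi(B_l) \]
for all $k$ and all disjoint nonempty sets $B_l$. Then
\[ \sum_i\phi(\{i\})\le10\,(4/\theta)^{\alpha(n)}\,\phi(\{1,\dots,n\}).\]
\end{lemma}

\begin{proof}
Discard the points with $\phi(\{i\})=0$, and round each remaining $\phi(\{i\})$ down to an integer power $w_i$ of 2. For $B\ne\emptyset$ put
\[ w(B)=\sum_{i\in B}w_i,\qquad\mu(B)=\max_{i\in B}w_i,\qquad k(B)=\lfloor w(B)/\mu(B)\rfloor .\]
Call $B$ \emph{$r$-good} if $|B|\le2A_r(\lceil k(B)/2\rceil)$. We prove by induction that
\begin{equation}\label{good}
 \phi(B)\ge\tfrac14(\theta/4)^r\,w(B)\qquad\text{for every $r$-good set $B$.}
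\end{equation}
Write $w,\mu,k$ for the three quantities attached to $B$, so that $k\mu\le w\le2k\mu$.

If $B$ is 1-good, then $|B|\le4k$. The points of weight at least $w/(8k)$ therefore carry at least half of the weight, so there are at least $k/2$ of them. Hence $\phi(B)\ge\theta w/16$.

Let $B$ be $(r+1)$-good, and list its points by decreasing weight. Each weight divides all preceding ones. So we can cut off consecutive blocks $B_1,\dots,B_k$, each of weight exactly $\mu$. Put $n_l=|B_l|$. The block $B_1$ is a singleton and is $r$-good. Since $\mu(B_{l+1})\le\mu/n_l$, we have $n_{l+1}\ge k(B_{l+1})\ge n_l$. If $B_{l+1}$ is not $r$-good, it follows that
\[ \lceil n_{l+1}/2\rceil>A_r(\lceil n_l/2\rceil).\]
If this happened $\lceil k/2\rceil$ times, we would get $\lceil n_k/2\rceil>A_{r+1}(\lceil k/2\rceil)$, contrary to the assumption on $B$. Thus at least $k/2$ blocks are $r$-good, and $\phi(B)\ge\theta\,\frac k2\cdot\frac14(\theta/4)^r\mu$. This proves \eqref{good}.

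Now let $B$ be the set of all remaining points. If $k\le4$, then $\phi(B)\ge\mu\ge w/5$. Otherwise $\lceil k/2\rceil\ge3$, and $B$ is $\alpha(n)$-good. Since $\sum\phi(\{i\})\le2w$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} ii)]
For $r\ge3$ we have $A_{r+1}(3)=A_r(4)=A_{r-1}(A_r(3))\ge2^{A_r(3)}$. So replacing $n$ by a fixed power of $n$ increases $\alpha(n)$ by a bounded amount. Let $(x_i)\subset E$ be ordered by decreasing norm.

Suppose $q>2$. Weak cotype $q$ and the second inequality in \eqref{pi2} give a constant $D\ge1$ with
\[ \sum_{l=1}^k\|y_l\|^2\le D^2k^{1-2/q}R(y_l)^2\qquad(y_1,\dots,y_k\in X).\]
Apply this to $y_l=\sum_{i\in B_l}\eps_ix_i$ and integrate. We see that $\phi(B)=R((x_i)_{i\in B})^q$ satisfies the hypothesis of Lemma \ref{ack} with $\theta=D^{-q}$. For $N=\lceil n^{q/(q-2)}\rceil$ we obtain $\sum_{i\le N}\|x_i\|^q\le C^{\alpha(n)}R(x_i)^q$. Moreover $\sum\|x_i\|^2\le nR(x_i)^2$ by \eqref{pi2}, and therefore
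\[ \sum_{i>N}\|x_i\|^q\le n^{q/2}N^{1-q/2}R(x_i)^q\le R(x_i)^q .\]

For $q=2$ take $\phi(B)=W((x_i)_{i\in B})^2$. By \eqref{H}, Lemma \ref{ack} applies with $\theta=H^{-2}$, and we use it for the first $n^2$ vectors. By \eqref{auer}, $\sum_{i>n^2}\|x_i\|^2\le W(x_i)^2$.
\end{proof}

\section{Extremal spaces of weak cotype}

We shall use a familiar criterion.

\begin{lemma}\label{tail}
Suppose that for every $k$ there is a closed subspace $X_k\subset X$ of codimension at most $k$ with $C_q^k(X_k)\le C$. Then $X$ is of weak cotype $q$.
\end{lemma}

\begin{proof}
Let $u:\ell_2^N\to X$ with $a_{2k}(u)>0$. We can choose successively orthonormal vectors $h_1,\dots,h_k\in u^{-1}(X_k)$ with $\|uh_i\|\ge a_{2k}(u)$, because at each step the available subspace has codimension less than $2k$. Hence $k^{1/q}a_{2k}(u)\le C\sqrt{\pi/2}\,\ell(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} iv)]
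Let $\|\cdot\|_T$ be Johnson's modified Tsirelson norm, which is equivalent to the usual one \cite{CO}. It is a lattice norm with $\|e_i\|_T=1$. We need two of its properties, both quoted in \cite[Section 3]{JN}.
\begin{enumerate}
\item[a)] $\sum_{j\le k}\|1_{B_j}y\|_T\le2\|y\|_T$ for disjoint sets $B_1,\dots,B_k\subset(k,\infty)$.
\item[b)] (\cite[Proposition 5]{BE}) Put $b_0(n)=n+1$ and $b_{r+1}(n)=b_r^{(n)}(n)$. For each $r\ge1$ there is $\xi\ne0$, supported in $[1,b_r(2)]$, with $\|\xi\|_T\le Cr2^{-r}\|\xi\|_1$.
\end{enumerate}
Let $y_1,\dots,y_k\ge0$ be finitely supported in $(k,\infty)$, with positive norming functionals $f_j$. Partition the support of $y=\sum y_i$ into sets $B_j$ on which $f_j=\max_if_i$. Then $\sum\|y_i\|_T\le\sum_jf_j(1_{B_j}y)\le2\|y\|_T$.

Let $X$ be the $q$-convexification, with norm $\|x\|=\|\,|x|^q\|_T^{1/q}$. For $k$ vectors supported in $(k,\infty)$, Khintchine's inequality now gives
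\[ \Big(\sum\|x_i\|^q\Big)^{1/q}\le2^{1/q}\Big\|\Big(\sum|x_i|^q\Big)^{1/q}\Big\|\le2^{1/q}\Big\|\Big(\sum|x_i|^2\Big)^{1/2}\Big\|\le2R(x_i).\]
By Lemma \ref{tail}, $X$ is of weak cotype $q$.

We have $2b_r(n)\le A_{r+2}(2n)$. This is clear for $r=0$, and the induction step is $2b_r^{(n)}(n)\le A_{r+2}^{(n)}(2n)\le A_{r+2}^{(2n)}(1)$. In particular $b_r(2)\le A_{r+3}(3)$. If $r=\alpha(n)-4\ge1$, the vectors $|\xi_i|^{1/q}e_i$ from b) therefore lie in $E_n=\operatorname{span}(e_1,\dots,e_n)$. They show that $\pi_{q,1}(id_{E_n})\ge c(2^r/r)^{1/q}$. The remaining values of $n$ only affect $c$.
\end{proof}

We turn to the construction needed for iii), which will also serve in Section 3. Fix $L\ge2$ and put
\[ K=6L,\quad\eta_t=K^{-t},\quad\delta_t=\exp(-K^t),\quad d_t=\lceil\delta_t^{-9}\rceil,\quad V_t=\ell_2^{d_t}.\]
Note that $D_s:=\sum_{1\le t\le s}d_t\le\delta_s^{-10}$. In the rest of this section constants depend only on $L$. For an integer $m$ let $J=\{m+1,\dots,2m\}$, and let $V=\bigoplus_{t\in J}V_t$ be the Euclidean sum.

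\begin{lemma}\label{rand}
For $m\ge m_0(L)$ there are a finite set $I$ and unit vectors $z_t(\omega)\in V_t$, for $t\in J$ and $\omega\in I$, such that $|\langle z_t(\omega),z_t(\omega')\rangle|\le\delta_t^4$ whenever $\omega\ne\omega'$, and
\begin{equation}\label{cov}
 \frac12\sum_t\frac{|y_t|^2}{d_t}\le\frac1{|I|}\sum_\omega\Big(\sum_t\langle z_t(\omega),y_t\rangle\Big)^2\le\frac32\sum_t\frac{|y_t|^2}{d_t}\qquad(y\in V).
\end{equation}
\end{lemma}

\begin{proof}
Let $D=\dim V$ and $|I|=16D^2$. Take all coordinates of all the vectors $\sqrt{d_t}\,z_t(\omega)$ to be independent random signs. We get $|I|$ sign vectors in $\mathbb R^D$. Their empirical second moment matrix has expected squared Hilbert--Schmidt distance at most $D^2/|I|$ from the identity. So \eqref{cov} fails with probability at most $1/4$. By Hoeffding's inequality the other condition fails with probability at most $2m|I|^2\exp(-1/(2\delta_{m+1}))$. This tends to 0, because $\log|I|\le CK^{2m}$.
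\end{proof}

Define $U_t:\ell_2(I)\to V_t$ by $U_ta=\sum_\omega a(\omega)z_t(\omega)$, and write $\hat h=U_t^*h$ for $h\in V_t$. Call $S\subset I$ \emph{$t$-small} if $|S|\le\delta_t^{-3}$. Such a set is also $j$-small for $j\ge t$. The Gram matrix of $(z_t(\omega))_{\omega\in S}$ is then within $\delta_t$ of the identity in operator norm. So for $a$ supported in $S$ and $h\in V_t$,
\begin{equation}\label{rip}
 |U_ta|^2\le2|a|^2,\qquad|1_S\hat h|^2\le2|h|^2,\qquad|1_SU_t^*U_ta-a|\le\delta_t|a| .
\end{equation}
We note one more elementary fact.
\begin{quote}
$(*)$ If $|1_S\xi|^2\le2$ for all $t$-small $S$, then $|\xi(\omega)|>\delta_t$ for at most $2\delta_t^{-2}$ points $\omega$.
\end{quote}
Indeed, a set of $\lfloor2\delta_t^{-2}\rfloor+1$ such points would be $t$-small and violate the hypothesis.

Let $\psi_t(r)=\min\{1,\max\{0,1+\eta_t\log r\}\}$, which vanishes on $[0,\delta_t]$. For $h\in V_t$ put
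\[ \tilde h(\omega)=\hat h(\omega)\,\psi_t\big(|\hat h(\omega)|/|h|\big),\qquad\tilde0=0 .\]
By \eqref{rip} and $(*)$, $\tilde h$ has at most $2\delta_t^{-2}$ nonzero coordinates, and $|\tilde h|\le\sqrt2|h|$.

The last datum of the construction is a triangular system in $\ell_2(J)$,
\begin{equation}\label{tri}
 v_t=\lambda_te_t+\sum_{j>t}c_{tj}e_j,\qquad\lambda_t\ge1,\quad|v_t|\le L\qquad(t\in J).
\end{equation}
For $h\in V_t$ and $x=(x_t)\in V$ define
\[ \Omega_t(h)=\sum_{j>t}c_{tj}U_j\tilde h,\qquad\Phi(x)=\sum_t\big(\lambda_tx_t+\Omega_t(x_t)\big),\qquad\rho(x)=|\Phi(x)| .\]
The maps $\Omega_t$ and $\Phi$ commute with multiplication by real scalars, and $|\Omega_t(h)|\le2L|h|$ by \eqref{rip}.

\begin{lemma}\label{zlin}
If $h_i\in V_t$ and $\sum h_i=0$, then $|\sum\Omega_t(h_i)|\le2L\eta_t\sum|h_i|$.
\end{lemma}

\begin{proof}
Fix a unit vector $y\in V$. Put $\xi=L^{-1}\sum_{j>t}c_{tj}\hat y_j$ and $\xi'(\omega)=\xi(\omega)\psi_t(|\xi(\omega)|)$. Then $\langle\Omega_t(h),y\rangle=L\langle\tilde h,\xi\rangle$. By \eqref{rip} and the Cauchy--Schwarz inequality, $\xi$ satisfies the hypothesis of $(*)$.

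Let $|h|=1$. The set $S$ on which $|\hat h|$ or $|\xi|$ exceeds $\delta_t$ has at most $4\delta_t^{-2}$ points, so it is $t$-small. For $a,b>0$,
\[ ab\,|\psi_t(a)-\psi_t(b)|\le\eta_t\,ab\,|\log(a/b)|\le\eta_t(a^2+b^2)/2 .\]
Summing over $S$ gives $|\langle\tilde h,\xi\rangle-\langle\hat h,\xi'\rangle|\le2\eta_t$. By homogeneity, $\langle\Omega_t(h),y\rangle$ differs by at most $2L\eta_t|h|$ from $L\langle\hat h,\xi'\rangle$, for every $h$. The latter expression is linear in $h$, and the lemma follows.
\end{proof}

For $s\in J$ let $V_{\ge s}=\bigoplus_{t\in J,\,t\ge s}V_t$. If $x\in V_{\ge s}$, the $j$-th component of $\Phi(x)$ shows that $|x_j|\le\rho(x)+2L\sum_{s\le t<j}|x_t|$. By induction,
\begin{equation}\label{grow}
 |x_j|\le(3L)^{j-s}\rho(x),\qquad\text{hence}\qquad\sum_j\eta_j|x_j|\le2\eta_s\,\rho(x).
\end{equation}

\begin{lemma}\label{norm}
There is a norm on $V$ with $\rho/3\le\|\cdot\|\le\rho$. For this norm, all $s\in J$ and all $k$,
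\begin{equation}\label{tc}
 T_2^k(V_{\ge s}),\ C_2^k(V_{\ge s})\le3\exp\big(48L\eta_s\lceil\log_2k\rceil\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\beta=4L\eta_s\le1/18$. If $x=\sum x^i$ with $x^i\in V_{\ge s}$, then Lemma \ref{zlin} and \eqref{grow} give
\[ \Big|\Phi(x)-\sum\Phi(x^i)\Big|\le\beta\Big(\rho(x)+\sum\rho(x^i)\Big).\]
In particular $\rho(x)\le3\sum\rho(x^i)$. Taking $s=m+1$, we see that
\[ \|x\|=\inf\Big\{\sum\rho(x^i):x=\sum x^i\Big\} \]
is a norm as required.

For $x,x'\in V_{\ge s}$ it also follows that
\[ \big|\Phi(x\pm x')-(\Phi(x)\pm\Phi(x'))\big|\le4\beta\big(\rho(x)+\rho(x')\big)\le6\beta\big(\rho(x)^2+\rho(x')^2\big)^{1/2}.\]
By the parallelogram law, $(\E\rho(x+\eps x')^2)^{1/2}$ and $(\rho(x)^2+\rho(x')^2)^{1/2}$ agree up to a factor $e^{12\beta}$. Splitting a family of $2^l$ vectors into halves, we find inductively that $(\E\rho(\sum\eps_ix^i)^2)^{1/2}$ and $(\sum\rho(x^i)^2)^{1/2}$ agree up to a factor $e^{12\beta l}$.
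\end{proof}

Let $Y_m=(V,\|\cdot\|)$. For $h\in V_t$ we have $\|h\|\le3L|h|$. If $h=az_t(\omega)$, then $\tilde h=a1_{\{\omega\}}$, because all other coordinates of $\hat h$ are removed by $\psi_t$. Consequently
\begin{equation}\label{copy}
 \rho\Big(\sum_ta_tz_t(\omega)\Big)=\Big|\sum_ta_tv_t\Big|\qquad(\omega\in I,\ a\in\mathbb R^J).
\end{equation}

Now choose a system \eqref{tri} for each $m=m_0,2m_0,4m_0,\dots$, always with the same $L$, and let $Y$ be the $\ell_2$-sum of the spaces $Y_m$. Every $t>m_0$ belongs to exactly one of the intervals $J$. For $s>m_0$ let $P_s$ be the coordinate projection onto the sum of the $V_t$ with $t<s$, and let $Y_{\ge s}=\ker P_s$. Estimate \eqref{tc} passes to $\ell_2$-sums, so it holds for $Y_{\ge s}$. In particular
\begin{equation}\label{tc2}
 T_2^k(Y_{\ge s}),\ C_2^k(Y_{\ge s})\le C\qquad\text{for }k\le\delta_s^{-44}.
\end{equation}

\begin{prop}\label{orl}
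The space $Y$ is $K$-convex and has the Orlicz property.
\end{prop}

\begin{proof}
For large $s$, \eqref{tc} gives $T_2^k(Y_{\ge s})\le Ck^{1/4}$ for all $k$. So this finite codimensional subspace is $K$-convex, and hence so is $Y$.

For the Orlicz property it suffices to prove
\begin{equation}\label{block}
 \sum\|x_i\|^2\le C\big(R(x_i)^2+4^{-m}W(x_i)^2\big)\qquad\text{for }(x_i)\subset Y_m .
\end{equation}
Indeed, we then apply \eqref{block} to the components of a family in $Y$, sum over $m$ and use $R\le W$.

Assume $W(x_i)=1$ and put $M_s=\delta_s^{-11}$. For $s\in J$, \eqref{grow} shows that $P_{s+1}$ has norm at most $K^s\le\delta_s^{-1}$ on $Y_m$. Its rank is at most $D_s$, so \eqref{auer} gives
\[ \sum_i\|P_{s+1}x_i\|\le M_s .\]
Let $s(i)$ be the least $s\in J$ with $\|P_{s+1}x_i\|>M_s^{-3}$, and let $s(i)=2m+1$ if there is none. Put $B_s=\{i:s(i)=s\}$, $x_i''=P_{s(i)}x_i$ and $x_i'=x_i-x_i''$. Note that $x_i''=0$ on $B_{m+1}$ and $x_i'=0$ on $B_{2m+1}$. For $s\in J$ we have
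\[ |B_s|\le M_s^4,\qquad\sum_{i\in B_{s+1}}\|x_i''\|^2\le M_s^{-2},\qquad R\big((x_i'')_{i\in B_{s+1}}\big)\le\sqrt{D_s}\,M_s^{-1}\le M_s^{-1/2},\]
where the last estimate uses John's theorem. Summing over $s$, both $(\sum\|x_i''\|^2)^{1/2}$ and $R(x_i'')$ are at most $2^{-m}$. Finally apply \eqref{tc2}, first to each family $(x_i')_{i\in B_s}\subset Y_{\ge s}$ and then to $m$ vectors in $Y_{\ge m+1}$:
\[ \sum_i\|x_i'\|^2\le C\sum_{s\in J}\E\Big\|\sum_{i\in B_s}\eps_ix_i'\Big\|^2\le C\,R(x_i')^2 .\]
Since $R(x_i')\le R(x_i)+2^{-m}$, this proves \eqref{block}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} iii)]
Take $L=2$ and $v_t=e_t+e_{2m}$ for all $t\in J$. Consider the vectors $x_\omega=|I|^{-1/2}\sum_tz_t(\omega)$ in $Y_m$. By \eqref{copy}, $\sum_\omega\|x_\omega\|^2\ge m^2/9$.

Let $G_t$ be independent centered Gaussian vectors in $V_t$ with covariance $d_t^{-1}\,id$. By \eqref{cov}, the covariance of $\sum g_\omega x_\omega$ is at most $3/2$ times that of $\sum G_t$. Using \eqref{tc2} for $m$ vectors, we get
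\[ \E\Big\|\sum_\omega g_\omega x_\omega\Big\|^2\le\frac32\,\E\Big\|\sum_tG_t\Big\|^2\le C\sum_t\E\|G_t\|^2\le C\sum_t\E|G_t|^2=Cm .\]
Thus $C_2(Y_m)\ge c\sqrt m$, while $\dim Y_m\le\exp(10K^{2m})$. For large $n$ take the largest $m=2^rm_0$ with $\exp(10K^{2m})\le n$, and any $n$-dimensional $E_n\supset Y_m$. Then $m\ge c\log\log n$. The remaining values of $n$ only affect $c$.
\end{proof}

\section{Weak Hilbert spaces}

The upper estimate uses two published results. By Johnson and Pisier \cite{JP}, for every $k$-dimensional subspace $F$ of a weak Hilbert space $X$ there is $T:X\to X$ with $T|_F=id_F$, $\|T\|\le C$ and $\rk T\le Ck$. By James \cite{JA}, for every superreflexive space and every $B$ there are $1<p<2$ and $C$ such that
\[ \Big\|\sum w_j\Big\|\le C\Big(\sum\|w_j\|^p\Big)^{1/p} \]
for all finite basic sequences $(w_j)$ in that space with basis constant at most $B$.

\begin{proof}[Proof of Theorem \ref{wh} i)]
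Let $u=\sum u_j$ be as in Proposition \ref{dec}. Put $\zeta_j=(u_je_i)_{i\le N}\in\ell_2(X)$, and consider $w_j=(\zeta_j,2^{-j}e_j)$ in the superreflexive space $\ell_2(X)\oplus_2\ell_2$. We claim that the $w_j$ with indices of a fixed parity form a basic sequence with constant depending only on $X$.

Let all indices have this parity, and fix $j$. Choose $T$ which is the identity on the ranges of the $u_l$ with $l\le j$, and which satisfies $\|T\|\le C$ and $\rk T\le CN_{j+1}$. Let $T$ act coordinatewise on $\ell_2(X)$. For $l\ge j+2$, \eqref{pi2} gives
\[ \|T\zeta_l\|\le\pi_2(Tu_l)\le C(N_{j+1}/N_l)^{1/2}\le CN_l^{-1/4}\le C4^{-l}.\]
For scalars $b_l$ and $w=\sum b_lw_l$ we have $2^{-l}|b_l|\le\|w\|$. Hence
\[ \Big\|\sum_{l\le j}b_l\zeta_l\Big\|=\Big\|T\sum_lb_l\zeta_l-\sum_{l\ge j+2}b_lT\zeta_l\Big\|\le C\|w\|,\]
which proves the claim.

By Proposition \ref{dec}, the $i$-th largest of the numbers $\|w_j\|$ is at most $C/\sqrt i$. James' theorem, applied to both parities, yields
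\[ \Big(\sum_i\|ue_i\|^2\Big)^{1/2}=\Big\|\sum_j\zeta_j\Big\|\le Cm^{1/p-1/2}.\]
So $C_2(E)\le C(\log\log n)^{1/p-1/2}$ for all $n$-dimensional $E\subset X$. After decreasing $p>1$, the same holds in $X^*$. Now \eqref{kw} gives the assertion with $\gamma=2/p-1<1$.
\end{proof}

For the lower estimate we return to the space $Y$ of Section 2.

\begin{prop}\label{proj}
Suppose that the systems \eqref{tri} also satisfy
\begin{equation}\label{bas}
 \Big|\sum_{t<s}a_tv_t\Big|\le L\Big|\sum_ta_tv_t\Big|\qquad(s\in J,\ a\in\mathbb R^J).
\end{equation}
Then $\sup_s\|P_s\|<\infty$, and $Y$ is a weak Hilbert space.
\end{prop}

\begin{proof}
It suffices to bound $P_s$ on $Y_m$ for $s\in J$. Let $\rho(x)=1$ and $y=\Phi(x)$. Put $a_j=\tilde x_j$ and $b_j=\sum_{t<j}c_{tj}a_t$, so that $y_j=\lambda_jx_j+U_jb_j$. The main step is to show that
\begin{equation}\label{key}
 \sum_\omega\Big|\sum_ta_t(\omega)v_t\Big|^2=\sum_j|\lambda_ja_j+b_j|^2\le C .
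\end{equation}

Let $S_j$ be the union of the supports of the $a_t$ with $t\le j$. It has at most $4\delta_j^{-2}$ points, so it is $j$-small. Write $\lambda_ja_j+b_j=r_j-\lambda_jp_j$, where
\[ r_j=1_{S_j}(\lambda_j\hat x_j+b_j),\qquad p_j=1_{S_j}(\hat x_j-a_j).\]
We have $r_j=1_{S_j}\hat y_j+(b_j-1_{S_j}U_j^*U_jb_j)$, and $|b_j|\le K^j$ by \eqref{grow}. So \eqref{rip} gives $|r_j|\le\sqrt2|y_j|+\delta_jK^j$. With $M(\omega)=(\sum_jr_j(\omega)^2)^{1/2}$ we conclude that $\sum_\omega M(\omega)^2\le C$.

Fix $\omega\in S_{2m}$, and let $\tau$ be the first index with $\omega\in S_\tau$. Then $a_j(\omega)=p_j(\omega)=0$ for $j<\tau$. For $j\ge\tau$ the definition of $r_j$ gives
\[ |\hat x_j(\omega)|\le M(\omega)+L\sum_{\tau\le t<j}|\hat x_t(\omega)|,\qquad\text{hence}\qquad|\hat x_j(\omega)|\le(2L)^{j-\tau}M(\omega).\]
For $0<r\le1$ we have
\[ 1-\psi_j(r)\le\eta_j\log(1/r)=\eta_j\big(2K^\tau+\log(\delta_\tau^2/r)\big)\le2K^{\tau-j}+\eta_j\delta_\tau^2/r .\]
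Taking $r=|\hat x_j(\omega)|/|x_j|$ when $\hat x_j(\omega)\neq0$, we obtain
\[ |p_j(\omega)|\le2\cdot3^{\tau-j}M(\omega)+\delta_\tau^2\,\eta_j|x_j| .\]
By \eqref{grow} it follows that $\sum_j|p_j(\omega)|\le3M(\omega)+\delta_\tau^2$. At most $2\delta_t^{-2}$ points have $\tau=t$. Therefore
\[ \sum_j|p_j|^2\le18\sum_\omega M(\omega)^2+4\sum_t\delta_t^2\le C .\]
Since $\lambda_j\le L$, this proves \eqref{key}.

The $j$-th component of $\Phi(P_sx)$ is $y_j$ if $j<s$, and $U_j\sum_{t<s}c_{tj}a_t$ if $j\ge s$. By \eqref{rip}, \eqref{bas} and \eqref{key},
\[ \rho(P_sx)^2\le1+2\sum_\omega\Big|\sum_{t<s}a_t(\omega)v_t\Big|^2\le C .\]
So the projections are uniformly bounded.

By Proposition \ref{orl}, $Y$ is $K$-convex and of weak cotype 2. Given $k$, take the least $s>m_0$ with $D_s>k$. The annihilator of $P_sY$ has codimension at most $k$ in $Y^*$, and it is $C$-isomorphic to $(Y_{\ge s})^*$. By \eqref{kw} and \eqref{tc2}, its cotype 2 constant on $k$ vectors is bounded. Lemma \ref{tail} shows that $Y^*$ is of weak cotype 2.
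\end{proof}

\begin{proof}[Proof of Theorem \ref{wh} ii)]
We use a conditional basis of Babenko's type. The function $w(\theta)=|\cot(\theta/2)|^\gamma$ is an $A_2$ weight on the circle, so the Riesz projection is bounded on $L_2(w)$ \cite{HMW}. Hence the functions $e^{it\theta}$, $t\in J$, satisfy \eqref{bas} with some $L=L(\gamma)\ge2$. They all have the same norm. Rescale them to vectors $v_t$ of norm $L$. By \eqref{bas}, each $v_t$ has distance at least 1 from the span of the later ones. Gram--Schmidt orthogonalization of their real span, starting from the last vector, puts them in the form \eqref{tri}. The resulting space $Y$ is a weak Hilbert space by Proposition \ref{proj}.

On $[-\pi,\pi]$ the modulus of $\sum_{t\in J}e^{it\theta}$ is at most $\min\{m,\pi/|\theta|\}$, and it is at least $m/2$ for $|\theta|\le1/m$. Integrating its square against $w(\theta)$ and against $w(\theta+\pi)=|\tan(\theta/2)|^\gamma$ gives
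\[ \Big|\sum_tv_t\Big|^2\ge c\,m^{1+\gamma},\qquad\Big|\sum_t(-1)^tv_t\Big|^2\le C\,m^{1-\gamma}.\]

Let $Q$ be a quadratic form on $Y_m$ with $\|x\|^2\le Q(x)\le\Delta^2\|x\|^2$. It is a sum of squares of linear forms, and the outer terms of \eqref{cov} do not change when $y_t$ is replaced by $(-1)^ty_t$. Therefore
\[ \sum_\omega Q\Big(\sum_tz_t(\omega)\Big)\le3\sum_\omega Q\Big(\sum_t(-1)^tz_t(\omega)\Big).\]
By \eqref{copy} this gives $|\sum v_t|^2\le27\Delta^2|\sum(-1)^tv_t|^2$, so $\Delta\ge cm^\gamma$. We conclude by choosing $m$ in terms of $n$ as in the proof of Theorem \ref{main} iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A space $X$ is $\log$-Hilbertian if every $n$-dimensional subspace is, with uniform constants, the direct sum of a Euclidean space and a space of dimension $O(\log n)$. Such a space satisfies
\[ d_n(X)\le2^{2^{C\log^*n}} \]
by \cite[Theorem 1.1 and Section 3]{JN}. Weak Hilbert spaces with an unconditional basis are $\log$-Hilbertian by \cite{NT}; see \cite[Section 4]{JN}. The displayed bound is $o(\sqrt{\log\log n})$, and up to a constant factor it passes to isomorphic copies of subspaces. So the space of Theorem \ref{wh} ii) with $\gamma=1/2$ has both required properties.
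\end{proof}

\begin{frem}
\begin{enumerate}
\item By \cite[Theorem 1.1]{JN}, the weak Hilbert spaces constructed here also fail the linear Johnson--Lindenstrauss lemma.
\item Let $Y$ be the space of Theorem \ref{main} iii). The $(2,1)$-summing norms of its subspaces are bounded, while their cotype 2 constants grow as fast as weak cotype 2 permits. So the maximum over signs, which \cite{JU} uses when $q=2$, cannot be replaced by the average.
\end{enumerate}
\end{frem}

\noindent 2020 Mathematics Subject Classification: Primary 46B07; Secondary 46B09, 47B10.
\end{document}
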